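# A generalized von Neumann theorem on varieties and applications to equations in primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Gowers norms control averages of bounded functions of linear forms over the integer points of a variety of high rank, even when the linear forms far outnumber the variables. As an application, we obtain the Hardy–Littlewood asymptotic formula for the prime solutions of a nondegenerate system of one equation of degree $k$ and $r$ linear equations in $r+O_k(r^{1-1/(2k+1)})$ variables. For a definite quadratic equation, $r+O(\sqrt r)$ variables suffice. The leading term $r$ is optimal, and it is half of what the square-root barrier of the circle method requires.

## 1. Introduction

### 1.1. Linear and nonlinear equations in the primes

There are two general methods for counting prime solutions of Diophantine systems. The first uses Gowers norms and applies to linear systems. Green, Tao and Ziegler [9, 10, 11] obtained the expected asymptotic formula for $r$ linear equations in general position in $r+2$ prime variables, where Fourier analysis needs $2r+1$.

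The second is the circle method. It was applied to diagonal systems by Hua [12] and Talmage [20], and to general systems by Cook and Magyar [5], Yamagishi [23], Liu and Zhao [17], and Liu and Xie [16]. For a single quadratic form, sharper results appear in [8, 24, 25].

In this paper we study systems containing both kinds of equations.

**Definition 1.1** (Nondegenerate system). Let $F$ be an integer form of degree $k\ge2$ in $s$ variables, and let $B$ be an $r\times s$ integer matrix with $1\le r<s$. The system
$$F(p_1,\dots,p_s)=N,\qquad B(p_1,\dots,p_s)^{T}=b \tag{1}$$
is *nondegenerate* if every $r\times r$ minor of $B$ is nonzero and the restriction of $F$ to $\ker B$ is a nonsingular form.

For integer solutions one can eliminate the linear equations, and Birch's theorem [2] applies with $r+O_k(1)$ variables. Elimination does not preserve primality, so the work cited above treats the linear equations by the circle method as well. For variables of size $X$ the main term has order $X^{s-r-k}$, and even square-root cancellation in the exponential sum leaves an error of size $X^{s/2}$. This is the square-root barrier $s>2(r+k)$; see [22] for a discussion. For a general $F$, the results of [16, 23] need many more variables than that.

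One is led to ask: *in the presence of a nonlinear equation, does each linear equation cost two prime variables, or only one?*

If the variety contains a rational plane, one can try to apply the linear theory on that plane, in the spirit of [3]. This reaches only a thin set of solutions. It is not available at all when $F$ is definite, as in problems of Waring–Goldbach or Hilbert–Kamke type of even degree.

### 1.2. Results for systems with many linear equations

We show that the cost is asymptotically one variable per equation.

**Corollary 1.2.** *For every $k\ge2$ there is a constant $C_k$ such that the Hardy–Littlewood asymptotic formula holds for the prime solutions of a nondegenerate system (1) in each of the following cases:*

*(i) $s\ge r+C_k\,r^{1-1/(2k+1)}$;*

*(ii) $k=2$, $F$ is positive definite on $\ker B$, and $s\ge r+2\sqrt{3r+15}+8$.*

The formula is written out in (3) below. It is uniform in $N$ and $b$, and saves an arbitrary power of the logarithm. One expects $r+O_k(1)$ variables to suffice, and we do not prove this. Our bounds are also not intended to compete with the known ones when $r$ is small.

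The general result is Theorem 2.7. It allows still more linear conditions when each involves few variables. For example, Balog [1] found arbitrarily large sets of primes whose pairwise averages are all prime. We can impose this condition in the Waring–Goldbach problem.

**Corollary 1.3.** *Let $k\ge2$ and let $n$ be sufficiently large in terms of $k$. There is a modulus $M$ such that every sufficiently large $N\equiv n\pmod M$ can be written as*
$$N=p_1^k+\dots+p_n^k,$$
*where all the numbers $p_i$ and $(p_i+p_j)/2$ are prime.*

### 1.3. Method and organization

The main step is a generalized von Neumann theorem (Theorem 2.6). As in [7, 9], we remove all functions but one by repeated use of the Cauchy–Schwarz inequality. The difficulty is that the variety has density a negative power of $X$, and the vertices of a cube do not lie on it independently. We therefore keep the equation throughout, and at each step we record the equations that the sides of a cube must satisfy. With these taken into account, each step loses only a power of $\log X$.

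We are left with a sum over cubes contained in the variety, involving one unknown function of one linear form. We write it as an integral of an exponential sum. This sum is uniformly small by Gowers uniformity, and its square root has a sharp mean value by Birch's form of Weyl's inequality.

For a definite quadratic form we take the sides of the cube in mutually orthogonal subspaces. Most of the equations then hold automatically, which gives the better exponent.

Cubes on varieties of high rank have been studied over finite fields by Cook and Magyar [4] and by Kazhdan and Ziegler [13]. Box norms on products of spheres were used by Lyall and Magyar [18]. Our input on the primes is the uniformity estimate of Leng [14], which builds on [15, 21].

Section 2 states the main theorems, and Section 3 derives the two corollaries. Sections 4 and 5 contain the tools. Theorem 2.6 is proved in Section 6 and Theorem 2.7 in Section 7.

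```
Lemmas 4.1, 4.2, 5.1  -->  Theorem 2.6 (A) --+
Lemmas 5.1, 6.1, 6.2  -->  Theorem 2.6 (B) --+-->  Theorem 2.7  -->  Corollaries 1.2, 1.3
Lemma 4.2             -->  Lemma 7.2       --+
                           Theorem 7.1     --+
```
*Figure 1: dependence of the results.*

## 2. Precise statement of the results

We write $e(\theta)=e^{2\pi i\theta}$, $[m]=\{1,\dots,m\}$, and $\mathbb E$ for an average. For a real vector $\alpha$, $|\alpha|$ is its sup norm and $\|\alpha\|$ is its distance to the integer lattice in that norm.

**Convention 2.1.** From now on $X\ge3$ and $L\ge1$, and we are given:

- a system $F=(F_1,\dots,F_t)$ of integer polynomials of degree $k\ge2$ in $n$ variables, whose parts of degree $k$ form the system $\dot F$;
- affine-linear maps $\psi_1,\dots,\psi_s:\mathbb Z^n\to\mathbb Z$ with nonzero linear parts $\dot\psi_i$, denoted collectively by $\Psi$;
- a smooth function $w:\mathbb R^n\to[0,1]$ supported in $[-L,L]^n$.

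We assume that the coefficients of $X^{-k}F(X\xi)$ and $X^{-1}\psi_i(X\xi)$, as polynomials in $\xi$, are bounded by $L$. Implied constants, and constants called $C$, may depend on $\dot F$, the $\dot\psi_i$, $L$, and bounds for the derivatives of $w$. They do not depend on $X$ or otherwise on the lower-order coefficients.

**Definition 2.2** (Rank). The *rank* $\operatorname{rk}G$ of a form $G$ on a complex vector space is the codimension of $\{\nabla G=0\}$. The rank of a system $P=(P_1,\dots,P_R)$ of forms of equal degree is the minimum of $\operatorname{rk}(\lambda\cdot P)$ over $\lambda\in\mathbb C^R\setminus\{0\}$.

The next definition adds a bound on dimensions to the notion of complexity in [9].

**Definition 2.3** (Separation). $\Psi$ is *$(m,\rho)$-separated* if, for each $i$, the forms $\dot\psi_j$ with $j\ne i$ can be divided into $m$ classes, possibly empty, such that the span of each class has dimension at most $\rho$ and does not contain $\dot\psi_i$.

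**Definition 2.4** (Regular pair). The pair $(F,\Psi)$ is *regular of order $m$* if one of the following holds.

(A) We have $m>k$, $\Psi$ is $(m,\rho)$-separated, and
$$\operatorname{rk}\dot F\ \ge\ 2k\rho+k2^{k+1}t^2m^{2k}.$$

(B) We have $t=1$, $k=2$, and $\dot F$ is positive definite. Any $\lfloor n/2\rfloor$ or fewer of the $\dot\psi_i$ are linearly independent, $n\ge\max(9,\,2+\sqrt{12s})$, and $m=\lfloor n/3\rfloor-1$.

In both cases the $\dot\psi_i$ are pairwise linearly independent.

**Definition 2.5** (Gowers norms). For a finitely supported $f:\mathbb Z\to\mathbb R$ and $d\in\mathbb Z^j$, put $\Delta_df(a)=\prod_{\omega\in\{0,1\}^j}f(a+\omega\cdot d)$ and
$$\|f\|_{U^j}=\Big(X^{-j-1}\sum_{a\in\mathbb Z}\sum_{d\in\mathbb Z^j}\Delta_df(a)\Big)^{1/2^j}.$$
If $f$ is supported in $[1,X']$ with $X'\asymp X$, this is comparable to the usual $U^j[X']$ norm.

**Theorem 2.6** (Generalized von Neumann theorem). *Let $(F,\Psi)$ be regular of order $m$. For all finitely supported $f_1,\dots,f_s:\mathbb Z\to[-1,1]$,*
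$$\Big|\sum_{x\in\mathbb Z^n,\ F(x)=0}w(x/X)\prod_{i=1}^sf_i(\psi_i(x))\Big|\ll X^{n-kt}(\log X)^C\min_i\|f_i\|_{U^{m+1}}^{c},$$
*where $c=2^{-m-1}$ in case (A) and $c=1$ in case (B).*

Let $\Lambda'(a)=\log a$ if $a$ is prime, and $\Lambda'(a)=0$ otherwise. Define the local densities
$$\beta_p=\lim_{j\to\infty}p^{jt}\,\mathbb E_{x\bmod p^j}\,\mathbf 1_{F(x)\equiv0\ (p^j)}\prod_{i=1}^s\frac p{p-1}\mathbf 1_{p\nmid\psi_i(x)},$$
$$\beta_\infty=\int_{\mathbb R^t}I(\gamma)\,d\gamma,\qquad I(\gamma)=\int_{\mathbb R^n}w(\xi)\,e\big(\gamma\cdot X^{-k}F(X\xi)\big)\,d\xi .$$

**Theorem 2.7** (Asymptotic formula). *Let $(F,\Psi)$ be regular, and suppose that $\psi_i(X\xi)>0$ for all $i$ and all $\xi$ in the support of $w$. Then for every $A>0$,*
$$\sum_{x\in\mathbb Z^n,\ F(x)=0}w(x/X)\prod_{i=1}^s\Lambda'(\psi_i(x))=\Big(\beta_\infty\prod_p\beta_p+O_A\big((\log X)^{-A}\big)\Big)X^{n-kt}. \tag{2}$$
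*Moreover, there is $\delta>0$, depending only on $\dot F$, such that $\beta_p=1+O(p^{-1-\delta})$ and $I(\gamma)\ll(1+|\gamma|)^{-t-\delta}$.*

The constant in (2) is ineffective, because Siegel's theorem is used.

## 3. Applications to equations in primes

In this section we assume Theorem 2.7 and derive the two corollaries. We use two standard facts. By Hensel's lemma, $\beta_p>0$ if $F$ has a nonsingular zero in $\mathbb Z_p^n$ at which all the $\psi_i$ are units. If the real zeros of $X^{-k}F(X\xi)$ in the support of $w$ are nonsingular, then $\beta_\infty$ is the integral of $w$ against a positive smooth density on that zero set.

*Proof of Corollary 1.2.* Let $W:\mathbb R^s\to[0,1]$ be smooth with compact support in $(0,\infty)^s$, and let $|b|\ll X$ and $|N|\ll X^k$. We may assume that $By=b$ has an integer solution. It then has one, $y_0$, with $|y_0|\ll X$.

Put $n=s-r$ and choose a basis of $\ker B\cap\mathbb Z^s$. The integer solutions of $By=b$ are then parametrized as $y=\Psi(x)$ with $x\in\mathbb Z^n$ and $\Psi(0)=y_0$. We apply Theorem 2.7 to the polynomial $F(\Psi(x))-N$ and the weight $w(\xi)=W(\Psi(X\xi)/X)$. Once regularity is checked, it gives
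$$\sum_{\mathbf p\text{ satisfying }(1)}W(\mathbf p/X)\prod_{i=1}^s\log p_i=\Big(\beta_\infty\prod_p\beta_p+O_A\big((\log X)^{-A}\big)\Big)X^{s-r-k}. \tag{3}$$

The leading form has rank $n$. Any $n$ of the $\dot\psi_i$ are linearly independent, since the complementary minor of $B$ is nonzero.

In case (i), take $\rho=\lfloor n/4k\rfloor$ and $m=\max(k+1,\lceil s/\rho\rceil)$. Then $\Psi$ is $(m,\rho)$-separated and $m\ll_k 1+r/n$. Condition (A) follows from $n/2\ge k2^{k+1}m^{2k}$. This holds when $n\ge C_kr^{2k/(2k+1)}$ and $C_k$ is large.

In case (ii), the hypothesis says that $\sqrt s\ge\sqrt3+\sqrt{r+5}$. Hence $n\ge2+\sqrt{12s}$. Also $n\ge9$, so (B) holds. ∎

*Proof of Corollary 1.3.* Take $X=N^{1/k}$ and
$$F(x)=\sum_{i=1}^n(2x_i+1)^k-N,\qquad \psi_{ij}(x)=x_i+x_j+1\quad(i\le j).$$
Then $\operatorname{rk}\dot F=n$. Divide $[n]$ into $g=8k$ blocks of size at most $\lceil n/g\rceil$. By symmetry, it is enough to check separation for a form $\psi_{1l}$.

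Group the forms not involving $x_1$ according to the pair of blocks containing their indices. Group the forms $\psi_{1j}$ with $j\ne l$ according to the block containing $j$. A class of the first kind does not span $\dot\psi_{1l}$, since it does not involve $x_1$. Neither does a class of the second kind, since $\dot\psi_{11},\dots,\dot\psi_{1n}$ are linearly independent. Thus $\Psi$ is $(g^2,2\lceil n/g\rceil)$-separated, and (A) holds for large $n$.

Choose $w$ supported in $(0,\infty)^n$ and positive at a point of $\sum(2\xi_i)^k=1$. Then $\beta_\infty\gg1$ for large $N$. Choose $p_0$, independent of $N$, such that $\prod_{p>p_0}\beta_p\ge1/2$. Put $a_p=2v_p(2k)+1$ and $M=\prod_{p\le p_0}p^{a_p}$.

Let $N\equiv n\pmod M$ and $p\le p_0$. Then $p^{a_p}\mid F(0)$ and $\partial_1F(0)=2k$. For any $x_2,\dots,x_n\in p^{a_p}\mathbb Z_p$, Hensel's lemma gives $x_1\in p\mathbb Z_p$ with $F(x)=0$. All $\psi_{ij}(x)$ are then units, so $\beta_p\ge p^{-a_p(n-1)}$. The left side of (2) is therefore positive for large $N$, and we take $p_i=2x_i+1$. ∎

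## 4. Birch's Lemma

The remaining sections prove Theorems 2.6 and 2.7. We start with the behavior of rank under restriction.

**Lemma 4.1.** *If $U$ is a subspace of codimension $c$ and $G$ is a form of degree at least 2, then*
$$\operatorname{rk}G-2c\le\operatorname{rk}(G|_U)\le\operatorname{rk}G.$$

*Proof.* Let $S$ and $S'$ be the singular loci of $G$ and $G|_U$. Both are cones, so all their components pass through the origin. We have $S\cap U\subset S'$, and $S\cap U$ has codimension at most $\operatorname{rk}G$ in $U$. This gives the upper bound. Also $S\cap U$ is cut out of $S'$ by the $c$ derivatives of $G$ transverse to $U$. Hence $\dim S'\le\dim S+c$, which gives the lower bound. ∎

Let $P=(P_1,\dots,P_R)$ be a system of integer forms of degree $k$ in $\nu$ variables, with $\operatorname{rk}P\ge R$. Put
$$K=\operatorname{rk}P-R+1,\qquad \kappa(P)=\frac{K}{2^{k-1}(k-1)R}.$$
For $\alpha\in\mathbb T^R$ define
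$$\mathcal W_P(\alpha)=\sup_{g,\mathcal B}X^{-\nu}\Big|\sum_{x\in\mathcal B\cap\mathbb Z^\nu}e(\alpha\cdot P(x)+g(x))\Big|,$$
where $g$ runs over real polynomials of degree less than $k$ and $\mathcal B$ over boxes with sides at most $X$. For $Z\ge1$, let $\mathfrak M(Z)$ be the set of $\alpha$ such that $\|q\alpha\|\le ZX^{-k}$ for some integer $1\le q\le Z$.

The next lemma is due to Birch [2, §§2–4]. We recall the proof because we need a power of $\log X$ in place of his factor $X^\varepsilon$.

**Lemma 4.2** (Birch's Lemma). *Write $\kappa=\kappa(P)$. If $\alpha\notin\mathfrak M(Z)$, then*
$$\mathcal W_P(\alpha)\ll_P(\log X)^\nu Z^{-\kappa}. \tag{4}$$
*Consequently, if $0<\theta\le1$ and $\theta\kappa>R+1$, then*
$$\int_{\mathbb T^R}\mathcal W_P^\theta\ll(\log X)^\nu X^{-kR},\qquad\int_{\mathbb T^R\setminus\mathfrak M(Z)}\mathcal W_P^\theta\ll(\log X)^\nu Z^{R+1-\theta\kappa}X^{-kR}. \tag{5}$$

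*Proof.* By Dirichlet's theorem, $\mathfrak M(Z)=\mathbb T^R$ unless $Z\ll X^{kR/(R+1)}\le X^{R(k-1)}$. Also (4) is trivial for bounded $Z$. So we may write $Z=C_0Y^{R(k-1)}$, with $1\le Y\le X$ and $C_0$ a large constant.

For $u=(u_1,\dots,u_{k-1})\in(\mathbb Z^\nu)^{k-1}$, let $J(u)$ be the $R\times\nu$ integer matrix with entries $\partial_{u_1}\cdots\partial_{u_{k-1}}\partial_jP_i$. Let $\mathcal N(H,\eta)$ count the $u$ with $|u|\le H$ and $\|\alpha J(u)\|<\eta$. Weyl differencing $k-1$ times removes $g$ and gives
$$\mathcal W_P(\alpha)^{2^{k-1}}\ll(\log X)^\nu X^{-(k-1)\nu}\mathcal N(X,X^{-1}).$$
Davenport's shrinking lemma gives
$$\mathcal N(X,X^{-1})\ll(X/Y)^{(k-1)\nu}\mathcal N(Y,Y^{k-1}X^{-k}).$$
For these two inequalities see [2, §2] or [6, Chapters 12 and 13].

Suppose that $J(u)$ has rank $R$ for some $u$ counted on the right. Let $q$ be the absolute value of a nonzero maximal minor. Then $q\ll Y^{R(k-1)}$, and Cramer's rule gives $\|q\alpha\|\ll Y^{R(k-1)}X^{-k}$. For large $C_0$ this contradicts $\alpha\notin\mathfrak M(Z)$.

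So all these $u$ lie on the cone $\{\operatorname{rank}J(u)<R\}$. Its intersection with the diagonal $u_1=\dots=u_{k-1}$ is the union of the singular loci of $\lambda\cdot P$ over $\lambda\in\mathbb P^{R-1}$. This union has codimension at least $K$ in $\mathbb C^\nu$. Hence the cone has codimension at least $K$, and it contains $O(Y^{(k-1)\nu-K})$ integer points with $|u|\le Y$. This proves (4).

Since $\mathfrak M(Z)$ has measure $O(Z^{R+1}X^{-kR})$, (5) follows by summing over dyadic values of $Z$. ∎

## 5. Box norms

Both cases of Theorem 2.6 end with the following estimate.

**Lemma 5.1.** *Let $f:\mathbb Z\to[-1,1]$ be finitely supported. For $j\in[m]$, let $Y_j$ be a finite nonempty set, let $\ell_j:Y_j\to\mathbb Z$, and let $\pi_j$ be the probability distribution of $\ell_j$ on $Y_j$. Put*
$$\square(a)=\mathbb E_{y^0,y^1\in Y_1\times\dots\times Y_m}\prod_{\omega\in\{0,1\}^m}f\Big(a+\sum_j\ell_j(y_j^{\omega_j})\Big).$$
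*Then $\square(a)\ge0$. If $b_1,\dots,b_m$ are complex functions bounded by 1, and $b_j(y)$ does not depend on $y_j$, then*
$$\Big|\mathbb E_y\,f\Big(a+\sum_j\ell_j(y_j)\Big)\prod_jb_j(y)\Big|\le\square(a)^{1/2^m}. \tag{6}$$
*Moreover,*
$$\sum_{a\in\mathbb Z}\square(a)\le X^{(m+2)/2}\,\|f\|_{U^{m+1}}^{2^m}\prod_j\|\pi_j\|_{\ell^2}. \tag{7}$$

*Proof.* The quantity $\square(a)$ is an average of squares. Inequality (6) follows from $m$ applications of Cauchy–Schwarz, the $j$-th of which doubles $y_j$ and removes $b_j$; see [9, Appendix B].

Let $\lambda_j$ be the distribution of $\ell_j(y_j^1)-\ell_j(y_j^0)$. By Young's inequality, $\|\lambda_j\|_{\ell^2}\le\|\pi_j\|_{\ell^2}$. Translating $a$, we get
$$\sum_a\square(a)=\sum_{d\in\mathbb Z^m}\prod_j\lambda_j(d_j)\sum_a\Delta_df(a).$$
Now apply Cauchy–Schwarz in $d$, and use the identity $\sum_d\big(\sum_a\Delta_df(a)\big)^2=X^{m+2}\|f\|_{U^{m+1}}^{2^{m+1}}$. ∎

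## 6. Proof of the generalized von Neumann theorem

Fix an index $i$, and write $\psi=\psi_i$, $f=f_i$ and $\varepsilon=\|f\|_{U^{m+1}}$. Let $S$ be the sum in Theorem 2.6. We will remove smooth weights by means of
$$w(x/X)=\int_{\mathbb R^n}\widehat w(\xi)\,e(\xi\cdot x/X)\,d\xi,\qquad\|\widehat w\|_{L^1}\ll1. \tag{8}$$

### 6.1. The high rank case

Assume (A), and divide the other forms into $m$ classes as in Definition 2.3. Let $V_j\subset\mathbb Z^n$ be the lattice on which the linear parts of the $j$-th class vanish, and let $n_j\ge n-\rho$ be its rank. Then $\dot\psi$ does not vanish on $V_j$.

Let $\Phi_j(x)$ be the product of the factors $f_l(\psi_l(x))$ over the $j$-th class. It is invariant under translation by $V_j$.

**Step 1: The equations of a cube.** For $x\in\mathbb Z^n$, $h\in V_1\times\dots\times V_m$ and $I\subset[m]$, put
$$P_I(x,h)=\sum_{J\subset I}(-1)^{|I\setminus J|}F\Big(x+\sum_{j\in J}h_j\Big).$$
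This vanishes if $h_j=0$ for some $j\in I$, and it vanishes identically if $|I|>k$. If $|I|=k$, it is multilinear in $(h_j)_{j\in I}$ and independent of $x$ and of the lower-order terms of $F$.

By Möbius inversion, all the points $x+\omega\cdot h$ with $\omega\in\{0,1\}^j$ are zeros of $F$ if and only if $P_I(x,h)=0$ for all $I\subset[j]$ with $|I|\le k$. The number of these scalar equations is
$$R_j=t\sum_{l\le k}\binom jl,\qquad\text{and}\qquad R_{j+1}=2R_j-t\binom jk. \tag{9}$$
Put $R=R_m$. Then $2\le R\le tm^k$.

Let $\Gamma$ be the lattice of those $(x,h)$ with $\dot\psi(x)=\dot\psi(h_1)=\dots=\dot\psi(h_m)=0$. It is a primitive sublattice of corank $m+1$ in $\mathbb Z^n\times\prod_jV_j$. Let $P^*$ be the system of the $R$ forms given by the degree $k$ parts $\dot P_I$, for $|I|\le k$, restricted to $\Gamma$. We claim that
$$\operatorname{rk}P^*\ge\operatorname{rk}\dot F-2(k\rho+1). \tag{10}$$

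Consider a combination $\sum_I\lambda_I\cdot\dot P_I$ with $\lambda_I\in\mathbb C^t$ not all zero, and choose $I$ minimal under inclusion with $\lambda_I\ne0$. Let $U\subset\mathbb C^n$ be the intersection of $\ker\dot\psi$ with the complex spans of the $V_j$ for $j\in I$. It has codimension at most $k\rho+1$.

If $I=\emptyset$, restrict the combination to $x=u\in U$, $h=0$. This gives $\lambda_I\cdot\dot F(u)$. Otherwise restrict it to $x=0$, $h_j=u\in U$ for $j\in I$, and $h_j=0$ for $j\notin I$. Only the term indexed by $I$ survives, and it equals
$$\Big(\sum_{J\subset I}(-1)^{|I\setminus J|}|J|^k\Big)\,\lambda_I\cdot\dot F(u).$$
The bracket counts the surjections $[k]\to I$, so it is nonzero. The two inequalities of Lemma 4.1 now give (10).

By (A) and (10),
$$\operatorname{rk}P^*-R+1\ge k2^{k+1}R^2-R-1\ge2^k(k-1)R(R+2),$$
and therefore
$$\kappa(P^*)\ge2(R+2). \tag{11}$$

For $k\le j\le m$, consider the $t\binom jk\le R$ forms $P_I$ with $I\subset[j]$ and $|I|=k$, on the lattice $V_1\times\dots\times V_j$. The same restriction argument shows that this system also satisfies the bounds (10) and (11). By orthogonality and (5) with $\theta=1$, the number of its zeros with $|h|\ll X$ is
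$$\ll(\log X)^C\,X^{n_1+\dots+n_j-kt\binom jk}. \tag{12}$$
For $j<k$ there are no such equations, and (12) is trivial.

**Step 2: Removing the other functions.** For $0\le j\le m$ put
$$G_j(x)=\mathbf 1_{F(x)=0}\,w(x/X)\,f(\psi(x))\prod_{l>j}\Phi_l(x),$$
$$S_j=\sum_{h\in V_1\times\dots\times V_j}\ \sum_{x\in\mathbb Z^n}\ \prod_{\omega\in\{0,1\}^j}G_j(x+\omega\cdot h),\qquad N_j=X^{n+n_1+\dots+n_j-kR_j}.$$
Thus $S_0=S$ and $N_0=X^{n-kt}$.

Let $j<m$, and split the sum over $x$ in $S_j$ into cosets of $V_{j+1}$. For fixed $h$, the factor $\prod_\omega\Phi_{j+1}(x+\omega\cdot h)$ is constant on each coset and bounded by 1. A pair consisting of $h$ and a coset contributes only if $h$ is counted in (12) and the coset meets $[-LX,LX]^n$. So the number $B_j$ of contributing pairs satisfies
$$B_j\ll(\log X)^CX^{n-n_{j+1}+n_1+\dots+n_j-kt\binom jk}=(\log X)^C\,\frac{N_j^2}{N_{j+1}},$$
where the equality is (9). By Cauchy–Schwarz,
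$$S_j^2\le B_j\sum_h\ \sum_{\mathcal C\in\mathbb Z^n/V_{j+1}}\Big(\sum_{x\in\mathcal C}\prod_{\omega\in\{0,1\}^j}G_{j+1}(x+\omega\cdot h)\Big)^2=B_jS_{j+1}.$$
Hence $(S_j/N_j)^2\ll(\log X)^CS_{j+1}/N_{j+1}$. Iterating,
$$(S/N_0)^{2^m}\ll(\log X)^C\,S_m/N_m. \tag{13}$$

**Step 3: The sum over cubes.** Let $P$ be the full system $(P_I)_{|I|\le k}$, and put $D=n+n_1+\dots+n_m$. By Step 1, $S_m=\int_{\mathbb T^R}T(\alpha)\,d\alpha$, where
$$T(\alpha)=\sum_{x,h}e(\alpha\cdot P(x,h))\prod_{\omega\in\{0,1\}^m}w\Big(\frac{x+\omega\cdot h}X\Big)f(\psi(x+\omega\cdot h)).$$
We bound $T$ in two ways.

First, split the sum into cosets of $\Gamma$, of which $O(X^{m+1})$ contribute. On each coset the factors involving $f$ are constant, and $\alpha\cdot P$ equals $\alpha\cdot P^*$ plus terms of lower degree. Restrict the summation to $O(1)$ boxes of side at most $X$ covering the support, and then expand the weights by (8). This gives
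$$|T(\alpha)|\ll X^D\,\mathcal W_{P^*}(\alpha). \tag{14}$$

Second, fix $x$ with $|x|\le LX$, and let $h_j$ run over $Y_j=\{h\in V_j:|h|\le2LX\}$. Each factor with $\omega\ne(1,\dots,1)$ is independent of some $h_j$. The same is true of each $P_I$, because $|I|\le k<m$. By (8), the weight at $\omega=(1,\dots,1)$ is a superposition of products of functions of a single $h_j$. So (6), with $\ell_j=\dot\psi$, gives
$$|T(\alpha)|\ll X^{D-n}\sum_{|x|\le LX}\square(\psi(x))^{1/2^m}\ll X^D\Big(\frac1X\sum_a\square(a)\Big)^{1/2^m}.$$
The last step uses Hölder's inequality and the fact that $\psi$ takes each value $O(X^{n-1})$ times. Since $\dot\psi$ does not vanish on $V_j$, we have $\|\pi_j\|_{\ell^2}^2\ll1/X$. Thus (7) yields
$$|T(\alpha)|\ll X^D\varepsilon. \tag{15}$$

Take the geometric mean of (14) and (15). By (11), we may apply (5) with $\theta=1/2$, and we obtain
$$S_m\ll X^D\varepsilon^{1/2}\int_{\mathbb T^R}\mathcal W_{P^*}^{1/2}\ll(\log X)^CN_m\,\varepsilon^{1/2}.$$
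Together with (13), this proves Theorem 2.6 in case (A). ∎

### 6.2. The definite quadratic case

We first construct the orthogonal subspaces.

**Lemma 6.1.** *Let $E$ be a rational vector space of dimension $n\ge3$ with a positive definite inner product. Let $v_1,\dots,v_s\in E$, where $1\le s\le\max(1,(n-2)^2/12)$, and suppose that any $\lfloor n/2\rfloor$ or fewer of these vectors are linearly independent. Put $m=\lfloor n/3\rfloor-1$. Then there is an orthogonal decomposition $E=E_0\oplus\dots\oplus E_m$ such that:*

*(i) $\dim E_0\ge3$, and $\dim E_j=3$ for $j\ge1$;*

*(ii) $v_1$ is orthogonal to none of $E_0,\dots,E_m$;*

*(iii) each of $v_2,\dots,v_s$ is orthogonal to one of $E_1,\dots,E_m$.*

*Proof.* We use induction on $n$. If $n\le5$, then $s=1$ and we take $E_0=E$.

Let $n\ge6$. Let $\mathcal C$ consist of $\min(s-1,\lfloor n/2\rfloor-1)$ of the vectors $v_2,\dots,v_s$. Then $\dim\mathcal C^\perp\ge\lceil n/2\rceil+1$. Since $v_1$ is not in the span of $\mathcal C$, it is not orthogonal to $\mathcal C^\perp$.

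Put $l=\lfloor(n-3)/2\rfloor=\lceil n/2\rceil-2$, so that $l+3\le\dim\mathcal C^\perp$. We can therefore choose a rational three-dimensional subspace $E_m\subset\mathcal C^\perp$ which is not orthogonal to $v_1$ and which meets the span of any $l$ or fewer of the $v_i$ trivially. Indeed, these are finitely many nonempty Zariski open conditions on a Grassmannian.

Project the vectors outside $\mathcal C$ orthogonally to $E_m^\perp$. Any $l$ or fewer of the projections are linearly independent. Their number is either 1 or
$$s-\lfloor n/2\rfloor+1\le\frac{(n-2)^2}{12}-\frac{n-3}2\le\frac{(n-5)^2}{12}.$$
The induction hypothesis, applied to $E_m^\perp$, finishes the proof. ∎

**Lemma 6.2.** *Let $d\ge3$. Let $G$ be an integer polynomial on $\mathbb Z^d$ with a fixed positive definite quadratic part and linear coefficients $O(X)$, and let $\ell$ be a fixed nonzero integer linear form. For a set $Y$ of points $y\in\mathbb Z^d$ with $|y|\ll X$, put $\mu(\tau,a)=\#\{y\in Y:G(y)=\tau,\ \ell(y)=a\}$. Then*
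$$\sum_{\tau,a}\mu(\tau,a)^2\ll X^{2d-3}(\log X)^3.$$

*Proof.* Fix a primitive sublattice $\Pi\subset\ker\ell$ of rank 2. The set $Y$ meets $O(X^{d-2})$ cosets of $\Pi$, and $O(X^{d-3})$ of them for each value of $\ell$.

On one coset we have $G=\frac12v^TAv+u\cdot v+\text{const}$, where $v\in\mathbb Z^2$ has size $O(X)$, $A$ is a fixed positive definite integer matrix, and $u\in\mathbb Z^2$ has size $O(X)$. Completing the square, $2\det(A)\,G=q(Av+u)+\text{const}$, where $q$ is the binary form with matrix $\operatorname{adj}A$.

The number of representations of a positive integer by $q$ is at most a constant times its number of divisors. So the coset contains $O(X^2(\log X)^3)$ pairs of points of $Y$ with equal values of $G$. The lemma follows from Cauchy–Schwarz over the cosets with a given value of $\ell$. ∎

*Proof of Theorem 2.6 in case (B).* Use $\dot F$ to identify linear forms with vectors, and apply Lemma 6.1 with $v_1$ corresponding to $\dot\psi$. Note that $m\ge2$. Put $V_j=E_j\cap\mathbb Z^n$ and $n_0=\dim E_0=n-3m$.

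It suffices to treat one of the $O(1)$ cosets of $V_0\oplus\dots\oplus V_m$. Write $x=x^*+y_0+\dots+y_m$ with $|x^*|\ll1$, and restrict each $y_j\in V_j$ to a box of side $O(X)$, so that the support of the weight is covered. By orthogonality,
$$F(x)=F(x^*)+\sum_{j=0}^mG_j(y_j),$$
where each $G_j$ is as in Lemma 6.2 and takes values $O(X^2)$ on the box.

Let $\mu_j$ be the counting function of Lemma 6.2 for $G_j$ and $\dot\psi|_{V_j}$. Put
$$r_j(\tau_j)=\sum_a\mu_j(\tau_j,a),\qquad r(\tau)=\prod_{j=1}^mr_j(\tau_j),\qquad\tau_0=-F(x^*)-\tau_1-\dots-\tau_m,$$
where $\tau=(\tau_1,\dots,\tau_m)$.

Fix $\tau$ with $r(\tau)>0$, and fix $y_0$ with $G_0(y_0)=\tau_0$. Then $(y_1,\dots,y_m)$ runs over the product of the sets $\{G_j=\tau_j\}$. Each factor $f_l(\psi_l(x))$ with $l\ne i$ is independent of some $y_j$ with $j\ge1$. We expand the weight by (8) and apply (6). Write $\square_\tau$ for the box average of Lemma 5.1 on these sets, formed with the translate $f(\psi(x^*)+\cdot)$. The contribution $S'$ of our coset satisfies
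$$|S'|\ll\sum_\tau\sum_{|a|\ll X}\mu_0(\tau_0,a)\,r(\tau)\,\square_\tau(a)^{1/2^m}.$$
By Cauchy–Schwarz, $|S'|^2\ll\Sigma_1\Sigma_2$, where
$$\Sigma_1=\sum_{\tau,a}\mu_0(\tau_0,a)^2\,r(\tau),\qquad\Sigma_2=\sum_\tau\sum_{|a|\ll X}r(\tau)\,\square_\tau(a)^{2/2^m}.$$

For $j\ge1$ we have $\|r_j\|_{\ell^1}\ll X^3$. Lemma 6.2 gives $\|r_j\|_{\ell^2}^2\ll X\sum\mu_j^2\ll X^4(\log X)^3$. Since $m\ge2$, it follows that
$$\|r_1*\dots*r_m\|_{\ell^\infty}\ll X^{3m-2}(\log X)^3.$$
Applying Lemma 6.2 to $\mu_0$, we get
$$\Sigma_1\ll X^{3m+2n_0-5}(\log X)^6. \tag{16}$$

Let $\pi_{j,\tau_j}$ be the distribution of $\dot\psi$ on $\{G_j=\tau_j\}$. There are $O(X^2)$ values of $\tau_j$, so by Cauchy–Schwarz and Lemma 6.2,
$$\sum_{\tau_j}r_j(\tau_j)\|\pi_{j,\tau_j}\|_{\ell^2}=\sum_{\tau_j}\Big(\sum_a\mu_j(\tau_j,a)^2\Big)^{1/2}\ll X^{5/2}(\log X)^{3/2}.$$
Hence (7) gives
$$\sum_{\tau,a}r(\tau)\,\square_\tau(a)\ll X^{3m+1}(\log X)^C\varepsilon^{2^m}.$$
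The total mass $\sum_\tau\sum_{|a|\ll X}r(\tau)$ is $O(X^{3m+1})$. By Hölder's inequality,
$$\Sigma_2\ll X^{3m+1}(\log X)^C\varepsilon^2. \tag{17}$$
Multiplying (16) and (17) gives $|S'|^2\ll X^{2n-4}(\log X)^C\varepsilon^2$, as required. ∎

## 7. Proof of the asymptotic formula

### 7.1. A model for the primes

Choose $X'\asymp X$ such that $1\le\psi_i(x)\le X'$ whenever $x\in\mathbb Z^n$ and $w(x/X)\ne0$. Put
$$z=\exp\big((\log X')^{1/10}\big),\qquad\Lambda_z(a)=\prod_{p<z}\frac p{p-1}\mathbf 1_{p\nmid a}.$$

**Theorem 7.1** (Leng; Tao and Teräväinen). *For all $j\ge2$ and $A>0$,*
$$\big\|(\Lambda'-\Lambda_z)\mathbf 1_{[1,X']}\big\|_{U^j}\ll_{j,A}(\log X)^{-A}.$$

We indicate how this statement is assembled from the literature. Let $\Lambda$ be the von Mangoldt function, and let $\Lambda_{\rm Siegel}$ be $\Lambda_z$ corrected for a possible Siegel zero of conductor $q_0$. Leng [14] proved that
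$$\|\Lambda-\Lambda_{\rm Siegel}\|_{U^j[X']}\ll\exp(-(\log X')^{c_j});$$
see also [19, Proposition 4.6]. By [21, Theorem 2.5], $\|\Lambda_{\rm Siegel}-\Lambda_z\|_{U^j[X']}\ll q_0^{-c_j}$, and Siegel's theorem gives $q_0\gg_A(\log X)^A$. Finally, $\Lambda-\Lambda'$ is supported on $O(X^{1/2})$ points of $[1,X']$, so its norm is bounded by a negative power of $X$.

### 7.2. Counting with periodic weights

For a periodic function $G$ on $\mathbb Z^n$, let $\|G\|_*$ be the sum of the absolute values of its Fourier coefficients. This norm is submultiplicative and dominates the sup norm. If $G$ has period $p$, define
$$\sigma_p(G)=\lim_{j\to\infty}p^{jt}\,\mathbb E_{x\bmod p^j}\,G(x)\mathbf 1_{F(x)\equiv0\ (p^j)}.$$
In both cases of Definition 2.4 we have $\kappa:=\kappa(\dot F)>t+1$. Under this condition, the next lemma is Birch's theorem with the dependence on a congruence condition made explicit.

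**Lemma 7.2.** *There is $0<\delta<1$ such that $I(\gamma)\ll(1+|\gamma|)^{-t-\delta}$ and*
$$\sigma_p(G)=\mathbb E\,G+O(\|G\|_*\,p^{-1-\delta}) \tag{18}$$
*for every $G$ of period $p$. Moreover, let $d$ be squarefree and $G=\prod_{p\mid d}G_p$, where $G_p$ has period $p$. Set $G_p=1$ for $p\nmid d$. Then*
$$\sum_{F(x)=0}w(x/X)G(x)=\Big(\beta_\infty\prod_p\sigma_p(G_p)+O\big(d\|G\|_*X^{-\delta}\big)\Big)X^{n-kt}.$$

*Proof.* Fix $\kappa'$ with $t+1<\kappa'<\kappa$. For $a\in\mathbb Z^t$ with $\gcd(a,q)=1$, let $S(a,q)$ be the mean value of $G(x)e(a\cdot F(x)/q)$. We first show that
$$S(a,q)\ll\|G\|_*\,q^{-\kappa'},\qquad I(\gamma)\ll(1+|\gamma|)^{-\kappa'}. \tag{19}$$
We may assume that $q$ and $|\gamma|$ are large.

For the first bound, expand $G$ in characters. Only characters of period $q$ contribute. Apply (4) with $q$ in place of $X$, noting that $a/q\notin\mathfrak M(q/2)$ at that scale.

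For the second, put $X_1=|\gamma|^{\kappa+2}$. Approximate $I(\gamma)$ by a Riemann sum of mesh $1/X_1$, with error $O(|\gamma|/X_1)$. At scale $X_1$ we have $\gamma X_1^{-k}\notin\mathfrak M(|\gamma|/2)$, so (8) and (4) give the bound.

By (19), the series $\mathfrak S=\sum_q\sum_aS(a,q)$, with $a$ running over primitive classes modulo $q$, converges absolutely. By the Chinese remainder theorem and orthogonality it equals $\prod_p\sigma_p(G_p)$. For $G$ of period $p$, the terms with $q$ a power of $p$ sum to $\sigma_p(G)$, and the term $q=1$ is $\mathbb E\,G$. This gives (18).

The sum to be evaluated is $\int_{\mathbb T^t}T(\alpha)\,d\alpha$, where now $T(\alpha)=\sum_xw(x/X)G(x)e(\alpha\cdot F(x))$. Expanding $w$ and $G$ gives $|T(\alpha)|\ll\|G\|_*X^n\mathcal W_{\dot F}(\alpha)$.

Put $Z=X^{1/(4t+6)}$. The major arcs $\alpha=a/q+\gamma X^{-k}$, with $q\le Z$ and $|\gamma|\le Z$, are disjoint and contain $\mathfrak M(Z)$. By (5), their complement contributes
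$$\ll\|G\|_*X^{n-kt}(\log X)^nZ^{t+1-\kappa}.$$
On a major arc, splitting $x$ into classes modulo $dq$ and comparing with an integral gives
$$T(\alpha)=X^nS(a,q)I(\gamma)+O(\|G\|_*\,dZ^2X^{n-1}).$$
The major arcs have measure $O(Z^{2t+1}X^{-kt})$, so the error term contributes $O(d\|G\|_*X^{n-kt-1/2})$. By (19), completing the sum over $q$ and the integral over $\gamma$ costs $O(\|G\|_*X^{n-kt}Z^{t+1-\kappa'})$. ∎

### 7.3. Completion of the proof

*Proof of Theorem 2.7.* On $[1,X']$, both $\Lambda'$ and $\Lambda_z$ are $O(\log X)$. Replace $\Lambda'$ by $\Lambda_z$ in (2), one factor at a time. By Theorems 2.6 and 7.1, this changes the sum by $O_A(X^{n-kt}(\log X)^{-A})$. It remains to evaluate
$$\prod_{p<z}\Big(1-\frac1p\Big)^{-s}\,\Sigma,\qquad\text{where}\qquad\Sigma=\sum_{F(x)=0}w(x/X)\prod_{p<z}(1-G_p(x)),$$
and $G_p$ is the indicator function of the condition $p\mid\psi_1(x)\cdots\psi_s(x)$.

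By inclusion–exclusion, $\|G_p\|_*\le2^s$. Since the $\dot\psi_i$ are pairwise independent, $\mathbb E\,G_p=s/p+O(p^{-2})$. Put $\sigma_p=\sigma_p(1)$ and $\sigma_p'=\sigma_p(G_p)$. By (18),
$$\sigma_p=1+O(p^{-1-\delta}),\qquad\sigma_p'=\frac sp+O(p^{-1-\delta}).$$
Hence
$$\beta_p=\Big(1-\frac1p\Big)^{-s}(\sigma_p-\sigma_p')=1+O(p^{-1-\delta}).$$

We now use Brun's pure sieve. Let $J=\lfloor(\log X)^{1/2}\rfloor$. Since $w\ge0$, the Bonferroni inequalities place $\Sigma$ between the two sums obtained by expanding $\prod_{p<z}(1-G_p)$ and keeping the products of at most $J$ and at most $J+1$ factors.

For these products, the number of terms, the moduli and the norms $\|\cdot\|_*$ are all $X^{o(1)}$. So the error terms in Lemma 7.2 contribute $O(X^{n-kt-\delta/2})$ in total. The main terms of the omitted products contribute
$$\ll X^{n-kt}\sum_{j>J}\frac1{j!}\Big(\sum_{p<z}\sigma_p'\Big)^j\ll X^{n-kt}e^{-J},$$
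because $\sum_{p<z}\sigma'_p\ll\log\log X$ and $\beta_\infty\prod_p\max(1,\sigma_p)\ll1$. Therefore
$$\Sigma=\Big(\beta_\infty\prod_{p<z}(\sigma_p-\sigma_p')\prod_{p\ge z}\sigma_p+O(e^{-J})\Big)X^{n-kt}.$$
Multiply by $\prod_{p<z}(1-1/p)^{-s}\ll(\log X)^s$. Both $\prod_{p\ge z}\sigma_p$ and $\prod_{p\ge z}\beta_p$ equal $1+O(z^{-\delta})$, and (2) follows. ∎

## References

[1] A. Balog, *Linear equations in primes*. Mathematika **39** (1992), 367–378.

[2] B. J. Birch, *Forms in many variables*. Proc. Roy. Soc. London Ser. A **265** (1962), 245–263.

[3] J. Brüdern, R. Dietmann, J. Liu, T. D. Wooley, *A Birch–Goldbach theorem*. Arch. Math. **94** (2010), 53–58.

[4] B. Cook, Á. Magyar, *On restricted arithmetic progressions over finite fields*. Online J. Anal. Comb. **7** (2012).

[5] B. Cook, Á. Magyar, *Diophantine equations in the primes*. Invent. Math. **198** (2014), 701–737.

[6] H. Davenport, *Analytic methods for Diophantine equations and Diophantine inequalities*. 2nd ed., Cambridge Univ. Press, 2005.

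[7] W. T. Gowers, *A new proof of Szemerédi's theorem*. Geom. Funct. Anal. **11** (2001), 465–588.

[8] B. Green, *Quadratic forms in 8 prime variables*. arXiv:2108.10401.

[9] B. Green, T. Tao, *Linear equations in primes*. Ann. of Math. **171** (2010), 1753–1850.

[10] B. Green, T. Tao, *The Möbius function is strongly orthogonal to nilsequences*. Ann. of Math. **175** (2012), 541–566.

[11] B. Green, T. Tao, T. Ziegler, *An inverse theorem for the Gowers $U^{s+1}[N]$-norm*. Ann. of Math. **176** (2012), 1231–1372.

[12] L. K. Hua, *Additive theory of prime numbers*. Transl. Math. Monogr. 13, Amer. Math. Soc., 1965.

[13] D. Kazhdan, T. Ziegler, *Polynomial functions as splines*. Selecta Math. **25** (2019).

[14] J. Leng, *Efficient equidistribution of nilsequences*. arXiv:2312.10772.

[15] J. Leng, A. Sah, M. Sawhney, *Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm*. arXiv:2402.17994.

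[16] J. Liu, S. Xie, *Forms in prime variables and differing degrees*. arXiv:2405.06523.

[17] J. Liu, L. Zhao, *On forms in prime variables*. Trans. Amer. Math. Soc. **376** (2023).

[18] N. Lyall, Á. Magyar, *Product of simplices and sets of positive upper density in $\mathbb R^d$*. Math. Proc. Cambridge Philos. Soc. **165** (2018), 25–51.

[19] L. Matthiesen, J. Teräväinen, M. Wang, *Quantitative asymptotics for polynomial patterns in the primes*. arXiv:2405.12190.

[20] A. Talmage, *Prime solutions of diagonal Diophantine systems*. arXiv:2209.06934.

[21] T. Tao, J. Teräväinen, *Quantitative bounds for Gowers uniformity of the Möbius and von Mangoldt functions*. arXiv:2107.02158.

[22] T. D. Wooley, *Subconvexity and the Hilbert–Kamke problem*. arXiv:2201.02699.

[23] S. Yamagishi, *Prime solutions to polynomial equations in many variables and differing degrees*. arXiv:1703.03332.

[24] L. Zhao, *The quadratic form in nine prime variables*. arXiv:1402.3697.

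[25] *Quadratic forms in seven prime variables*. arXiv:2612.23857.
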